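\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,array}
\usepackage[text={16cm,24cm},top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\B}{{\mathbb{B}}}
\newcommand{\G}{{\mathbf{G}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}

\title{Twisted periods of a polynomial flat structure\\ and a new non-arithmetic lattice in $PU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two flat coordinate systems of a polynomial Frobenius manifold are related by the quotient map of a finite Coxeter group. We study a three-dimensional polynomial flat structure, coming from an algebraic solution of Painlev\'e VI, in which this role is played by a lattice acting on the complex two-dimensional ball.

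The lattice is non-arithmetic and is generated by complex reflections of orders $3$, $3$ and $6$. It has adjoint trace field $\Q(\sqrt6)$ and Euler characteristic $5/6$. We prove that it lies in none of the 22 commensurability classes of non-arithmetic lattices in $PU(2,1)$ found by Mostow, Deligne--Mostow and Deraux--Parker--Paupert.
\end{abstract}

\section{Introduction}

A Frobenius manifold has two distinguished systems of flat coordinates, one for the metric and one for the intersection form \cite{Du1}. In the polynomial case the passage from the second system to the first is the quotient map of a finite Coxeter group. Feigin, Valeri and Wright computed this passage for most of the known algebraic Frobenius manifolds of dimension at most four \cite{FVW}. In their examples the group is still finite, but its orbit space has to be replaced by a branched cover.

Flat coordinates of the intersection form belong to a one-parameter family of functions, the twisted periods, whose monodromy is generated by complex reflections \cite{Gi,Du2}. Twisted periods are also defined for flat structures without a metric \cite{Ma,AL,KMS}. In dimension three such structures correspond to solutions of the Painlev\'e VI equation \cite{KMS}. One can therefore ask when the relation between flat coordinates and twisted periods is again a quotient map, now by an infinite discrete group, and which groups arise in this way.

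The two-dimensional case shows what to expect. Consider the prepotential
\begin{equation*}
F=\tfrac12t_1^2t_2+t_2^{m+1},\qquad m\in\Q,\quad m>2.
\end{equation*}
The ratio of two twisted periods of degree $\nu$ is a Schwarz triangle function of $t_1^2/t_2^m$ with angles $\pi/2$, $\pi/m$ and $\pi/b$, where $1/b=1/2-1/m+\nu$. Suppose that $m$ and $b\geq2$ are integers. For $\nu=1/m$ this function inverts the quotient map of a dihedral group, and for $\nu<0$ it inverts the quotient map of a Fuchsian triangle group. Most of these triangle groups are non-arithmetic.

In dimension $n+1\geq3$ the corresponding groups are lattices in $PU(n,1)$, and non-arithmetic ones are very scarce. The first were constructed by Mostow \cite{Mo} and by Deligne and Mostow \cite{DM}. Deraux, Parker and Paupert found further examples and showed that the combined list consists of 22 commensurability classes in $PU(2,1)$ \cite{DPP1,DPP2}. Couwenberg, Heckman and Looijenga obtained lattices from finite reflection groups \cite{CHL}. Deraux showed that one of these gives a second non-arithmetic class in $PU(3,1)$ \cite{De3}, and Yu recently obtained a non-arithmetic lattice from a mirror in the same construction \cite{Yu}. Whether $PU(2,1)$ contains infinitely many non-arithmetic classes is a long-standing question, which we do not settle.

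\smallskip

In this work we construct a new commensurability class. Put $\omega=e^{2\pi i/3}$ and
\begin{equation}\label{matrices}
\begin{gathered}
R_1=\begin{pmatrix}\omega&1&\omega^2+\omega\sqrt{-2}\\0&1&0\\0&0&1\end{pmatrix},\qquad
R_2=\begin{pmatrix}1&0&0\\-\omega&\omega&\sqrt{-2}+\sqrt{-3}\\0&0&1\end{pmatrix},\\
R_3=\begin{pmatrix}1&0&0\\0&1&0\\\sqrt{-2}-\omega&-1&-\omega^2\end{pmatrix}.
\end{gathered}
\end{equation}
These are complex reflections of orders $3,3,6$. We prove the following statements about the projective group $\Gamma$ which they generate.
\begin{itemize}
\item $\Gamma$ is a non-cocompact, non-arithmetic lattice in $PU(2,1)$ with adjoint trace field $\Q(\sqrt6)$ and Euler characteristic $5/6$ (Theorems \ref{thmBall} and \ref{thmGen}).
\item The Euler characteristic of every lattice commensurable with $\Gamma$ has numerator divisible by $5$ (Theorem \ref{thmFive}). Consequently $\Gamma$ lies in none of the 22 classes above. Nor is it commensurable with a mirror stabiliser in any of the lattices of \cite{CHL} (Corollary \ref{corNew}).
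\item The quotient map of $\Gamma$ is inverted by the twisted periods of degree $-7/24$ of an explicit polynomial flat structure with degrees $1,\frac14,\frac1{24}$ (Theorem \ref{thmPeriods}).
\end{itemize}

The lattices studied in \cite{DPP1,DPP2} are generated by reflections of one order. Our example comes from a discriminant with two components, which carry reflections of different orders. We prove discreteness by checking equality in the logarithmic Miyaoka--Yau inequality. This method goes back to Hirzebruch \cite{BHH}, and Deraux used it to recover several lattices of \cite{DPP2} in \cite{De1,De2}. To separate commensurability classes we use a characteristic number of the Galois conjugate representation. It is a topological form of the volume ratio of McMullen \cite{Mc}, and is close to the invariants of Kappes and M\"oller \cite{KM}. An integrality property of this number means that we only have to compute it for $\Gamma$ itself.

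\smallskip

The paper is organised as follows. Section \ref{sec2} recalls the uniformisation theorem and sets up the commensurability invariant. In Section \ref{sec3} we construct the lattice, find its generators and show that it is new. In Section \ref{sec4} we describe the flat structure and its twisted periods. That section explains where the example comes from, and Section \ref{sec3} does not depend on it.

\section{General approach}\label{sec2}

\subsection{Notations}

Let $h$ be a Hermitian form of signature $(2,1)$ on $\C^3$. The ball $\B\subset\PP^2$ is the set of negative lines. We write $\mathcal O(-1)$ for its tautological bundle and $K_\B$ for its canonical bundle. As equivariant bundles, $K_\B$ and $\mathcal O(-3)$ differ by a character of $U(h)$. Suppose that $g\in U(h)$ has eigenvalues $\lambda,\lambda',\lambda''$, where $\lambda$ belongs to a negative eigenvector. Then $g$ acts on the tangent space at the corresponding fixed point with eigenvalues $\lambda'/\lambda$ and $\lambda''/\lambda$.

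A complex reflection is a matrix $R$ with eigenvalues $1,1,\zeta$, where $\zeta\neq1$, such that $R-1$ has rank one. A $\zeta$-eigenvector is called a root.

For a lattice $\Lambda\subset PU(h)$ we denote by $\chi(\Lambda)$ the orbifold Euler characteristic of $\Lambda\backslash\B$. Two lattices are commensurable if, after conjugating one of them by an isometry of $\B$, their intersection has finite index in both. The adjoint trace field is generated by the numbers $\tr\operatorname{Ad}g=|\tr g|^2-1$, where $g\in U(h)$ represents an element of $\Lambda$. It is a commensurability invariant. If $\Lambda$ is arithmetic and not cocompact, then this field is $\Q$ (see \cite[Section 12]{DM} and \cite{DPP2}).

\subsection{Uniformisation}

We use the following theorem of Kobayashi, Nakamura and Sakai \cite{KNS,Ko}.

\begin{theorem}\label{thmKNS}
Let $X$ be a normal projective surface and let $D=\sum(1-1/b_j)C_j$ with integers $b_j\geq2$. Assume that $(X,D)$ is log canonical and that $K_X+D$ is ample. Let $X^\circ$ be the complement of the finite set where $(X,D)$ is not log terminal, regarded as an orbifold with weight $b_j$ along $C_j$. Then
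\begin{equation*}
(K_X+D)^2\leq3\chi^{\mathrm{orb}}(X^\circ).
\end{equation*}
If equality holds, then $X^\circ=\Gamma\backslash\B$ as orbifolds, for a lattice $\Gamma\subset PU(2,1)$.
\end{theorem}

In the case of equality $K_\B$ descends to $K_X+D$. At smooth points of $X$ we shall meet four local models.
\begin{enumerate}
\item[(i)] Two transversal branches of weights $b,b'$. The local group has order $bb'$.
\item[(ii)] The curve $x^2=\tau^3$ with weight $3$. This is the discriminant of the Shephard--Todd group $G_4$, of order $24$.
\item[(iii)] Two smooth branches with contact of order two and weights $3,3$. This is the discriminant of the group $G_5$, of order $72$.
\item[(iv)] Two smooth branches with contact of order two and weights $3,6$. The blow-up with weights $(1,2)$ separates the branches, and its exceptional curve has log discrepancy $3-2(\frac23+\frac56)=0$. This point is log canonical but not log terminal.
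\end{enumerate}

\subsection{Degrees on an orbifold sphere}

Let $\Sigma$ be a sphere with four cone points and $\chi^{\mathrm{orb}}(\Sigma)<0$. Its orbifold fundamental group is generated by loops $\gamma_1,\gamma_2,\gamma_3$ around three of the points, and $(\gamma_1\gamma_2\gamma_3)^{-1}$ is a loop around the fourth. A representation $\rho$ of this group in $U(h)$ admits an equivariant map from the universal cover of $\Sigma$ to $\B$. Pulling back $\mathcal O(-1)$ gives an orbifold line bundle on $\Sigma$, whose degree we denote by $d(\rho)\in\Q$. The pull-back of $K_\B$ has degree $3d(\rho)$.

\begin{lemma}\label{lemDeg}
Suppose that the $\rho(\gamma_j)$ are complex reflections with positive roots, and that $\rho(\gamma_1\gamma_2\gamma_3)$ has a negative eigenvector with eigenvalue $e^{2\pi i\mu}$. Then
\begin{equation*}
d(\rho)\equiv\pm\mu\pmod\Z,\qquad |d(\rho)|\leq-\tfrac12\chi^{\mathrm{orb}}(\Sigma).
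\end{equation*}
\end{lemma}
\begin{proof}
Modulo $\Z$, the degree of an orbifold line bundle is, up to a common sign, the sum of the exponents of its isotropy characters. A reflection with a positive root acts trivially on every negative line that it preserves, so only the fourth point contributes. The inequality is the Milnor--Wood inequality for $PU(2,1)$ (see \cite{To}), applied to a finite cover of $\Sigma$ by a closed surface.
\end{proof}

\subsection{A commensurability invariant}\label{secInv}

Let $k=\Q(\sqrt6)$ and $\ell=\Q(\sqrt{-2},\sqrt{-3})$. Let $\sigma$ be the automorphism of $\ell$ which fixes $\sqrt{-3}$ and changes the sign of $\sqrt{-2}$. Assume that $h$ has entries in $\ell$ and that $h^\sigma$ also has signature $(2,1)$. Then $\G=PU(h)$ is an adjoint algebraic group over $k$, and $\sigma$ gives a homomorphism
\begin{equation*}
\sigma\colon\G(k)\to PU(h^\sigma)\cong PU(2,1).
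\end{equation*}

Let $\Lambda\subset\G(k)$ be a lattice in $PU(h)$. We define $c_\Lambda\in H^2(\Lambda;\Z)$ as the pull-back under $\sigma$ of the equivariant first Chern class of the canonical bundle of the ball of $h^\sigma$. Let $N$ be the compact orbifold obtained from $\Lambda\backslash\B$ by removing open horoball neighbourhoods of the cusps. Let $\Z_{(5)}$ be the ring of rational numbers with denominator prime to $5$.

\begin{proposition}\label{propInv}
The class $c_\Lambda$ lifts to a class $\tilde c\in H^2(N,\partial N;\Z_{(5)})$. The number
\begin{equation*}
v(\Lambda)=\langle\tilde c\cup c_\Lambda,[N]\rangle\in\Z_{(5)}
\end{equation*}
does not depend on the lift, even among rational lifts. If $\Lambda'\subset\Lambda$ has finite index $m$, then $v(\Lambda')=m\,v(\Lambda)$.
\end{proposition}
\begin{proof}
We first show that $\G(k)$ has no element $g$ of order $5$. The trace of $\operatorname{Ad}g$ would lie in $k\cap\Q(e^{2\pi i/5})=\Q$. Hence the four primitive fifth roots of unity would occur with equal multiplicities among the six ratios of eigenvalues of $g$. Each would occur once, and two ratios would equal $1$. But then $g$ has a double eigenvalue, and its non-trivial ratios take only two values, a contradiction.

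So all point stabilisers of $\Lambda$ have order invertible in $\Z_{(5)}$. With these coefficients, the cohomology of $\Lambda$ is that of the underlying space of $N$. Likewise, the cohomology of a cusp subgroup $P$ is that of the corresponding component of $\partial N$.

The unipotent elements of $P$ form a subgroup $P_0$. The quotient $P/P_0$ is a group of rotations of a lattice in $\C$, so its order is $1,2,3,4$ or $6$. The group $\sigma(P_0)$ is again unipotent, so it lies in a contractible subgroup of $PU(h^\sigma)$. Therefore $c_\Lambda$ restricts to zero on $P_0$. By transfer it restricts to zero in $H^2(P;\Z_{(5)})$, and a lift $\tilde c$ exists.

Two lifts differ by the coboundary of a class in $H^1(\partial N)$. The product of such a coboundary with $c_\Lambda$ vanishes, because $c_\Lambda$ vanishes on $\partial N$. The last statement follows by pulling $\tilde c$ back to the cover of degree $m$.
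\end{proof}

\section{The lattice}\label{sec3}

\subsection{The discriminant}

Consider the binary quartics
\begin{equation}\label{pq}
p=27(r+s)^4,\qquad q=256\,r^3s.
\end{equation}
They satisfy
\begin{equation}\label{pminusq}
p-q=(r-3s)^2(27r^2+14rs+3s^2).
\end{equation}
In the weighted projective plane $\PP(1,1,4)$ with coordinates $(r:s:x)$ we define three curves
\begin{equation*}
C_1\colon\ x^2=4pq,\qquad C_2\colon\ x=p+q,\qquad C_3\colon\ s=0.
\end{equation*}
The branches of $C_1\cup C_2$ are $x=u_j$, where
\begin{equation}\label{ui}
u_1=-2\sqrt{pq},\qquad u_2=2\sqrt{pq},\qquad u_3=p+q.
\end{equation}
On the chart $s=1$ we write $\tau=r$.

\begin{lemma}\label{lemSing}
The curves $C_1,C_2,C_3$ are irreducible and rational. The vertex $O=(0:0:1)$ lies on $C_3$ only. Away from $O$, the singular points of their union are as follows:
\begin{enumerate}
\item[(a)] a singularity of $C_1$ of type $x^2=\tau^3$, over $\tau=0$;
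\item[(b)] two branches of $C_1$ with contact of order two, over $\tau=-1$;
\item[(c)] a contact of order two between $C_1$ and $C_3$;
\item[(d)] two contacts of order two between $C_1$ and $C_2$, over the roots of $27\tau^2+14\tau+3$;
\item[(e)] a contact of order four between $C_1$ and $C_2$, over $\tau=3$;
\item[(f)] a transversal intersection of $C_2$ and $C_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curve $C_1$ is birational to the conic $y^2=rs$. The points (a), (b) and (c) are the zeros of $pq$, and $C_2$ avoids them because $p$ and $q$ have no common zero. The points (d) and (e) come from (\ref{pminusq}) and from the identities $u_3-u_2=(\sqrt p-\sqrt q)^2$ and $u_3-u_1=(\sqrt p+\sqrt q)^2$. Finally, $C_2$ is a section of the projection to $(r:s)$, which gives (f).
\end{proof}

Let $X\to\PP(1,1,4)$ be the weighted blow-up of the point (e), with weights $1$ and $4$ for the local coordinates $\tau-3$ and $x-u_3$. Let $C_4$ be the exceptional curve. We keep the names $C_1,C_2,C_3$ for the strict transforms. The curves $C_1$ and $C_2$ meet $C_4$ transversally at two distinct smooth points of $X$. There is one singular point $O'$ of $X$ on $C_4$.

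We assign the weights $3,6,6,2$ to $C_1,C_2,C_3,C_4$, so that
\begin{equation*}
D=\tfrac23C_1+\tfrac56C_2+\tfrac56C_3+\tfrac12C_4.
\end{equation*}
At $O$ and $O'$ the pair $(X,D)$ has the following orbifold charts, with cyclic groups of orders $24$ and $8$:
\begin{align}
O\colon&\quad x=1,\quad s=z^6, & (z,r)&\mapsto(e^{2\pi i/24}z,\ ir),\label{chartO}\\
O'\colon&\quad \tau-3=\xi\zeta^2,\quad x-u_3=\zeta^8, & (\xi,\zeta)&\mapsto(-i\xi,\ e^{2\pi i/8}\zeta).\label{chartO2}
\end{align}
The three points (c) and (d) are of type (iv). All other points are orbifold points. Hence $(X,D)$ is log canonical, and $X^\circ$ is the complement of three smooth points of $X$.

\subsection{The ball quotient}

Let $H$ be the pull-back to $X$ of the class of a curve $r=\mathrm{const}\cdot s$. The classes $H$ and $C_4$ form a basis of $H^2(X;\Q)$, and
\begin{equation}\label{inters}
H^2=\tfrac14,\qquad H\cdot C_4=0,\qquad C_4^2=-\tfrac14.
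\end{equation}

\begin{theorem}\label{thmBall}
The orbifold $X^\circ$ is the quotient of $\B$ by a lattice $\Gamma\subset PU(2,1)$. This lattice has three cusps, and $\chi(\Gamma)=5/6$.
\end{theorem}
\begin{proof}
We have
\begin{equation*}
K_X=-6H+4C_4,\qquad C_1=8H-4C_4,\qquad C_2=4H-4C_4,\qquad C_3=H.
\end{equation*}
Therefore
\begin{equation}\label{KD}
K_X+D=\tfrac72H-\tfrac32C_4=2H+\tfrac32(H-C_4),\qquad(K_X+D)^2=\tfrac{49}{16}-\tfrac9{16}=\tfrac52.
\end{equation}
The class $H$ is nef, and it is positive on every curve other than $C_4$. The class $H-C_4$ is that of the strict transform of the curve $r=3s$. This curve is irreducible and has self-intersection zero, so $H-C_4$ is nef. Also $(H-C_4)\cdot C_4>0$. By the Nakai criterion $K_X+D$ is ample.

There are ten special points on $X$. Three of them are removed in $X^\circ$, and the other seven have local groups of the following orders:
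\begin{equation*}
\begin{array}{c|ccccccc}
\text{point}&\text{(a)}&\text{(b)}&\text{(f)}&C_1\cap C_4&C_2\cap C_4&O&O'\\\hline
\text{order}&24&72&36&6&12&24&8
\end{array}
\end{equation*}
The reciprocals of these orders add up to $1/2$.

On the normalisations of $C_1,C_2,C_3,C_4$ the special points have $7,4,3,3$ preimages, respectively. So the curves with their special points removed have Euler characteristics $-5,-2,-1,-1$. The topological Euler characteristic of $X$ is $4$. Hence the complement of the four curves has Euler characteristic $4+9-10=3$, and
\begin{equation*}
\chi^{\mathrm{orb}}(X^\circ)=3-\tfrac53-\tfrac26-\tfrac16-\tfrac12+\tfrac12=\tfrac56.
\end{equation*}
By (\ref{KD}), equality holds in Theorem \ref{thmKNS}. The cusps are the three removed points.
\end{proof}

\subsection{Generators}

Put $\theta=\sqrt{-2}+\sqrt{-3}$. The matrices (\ref{matrices}) act on the standard basis by $R_je_l=e_l+a_{jl}e_j$, where
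\begin{equation}\label{cartan}
A=(a_{jl})=\begin{pmatrix}\omega-1&1&b_0\\-\omega&\omega-1&\theta\\a_0&-1&\omega\end{pmatrix},\qquad a_0=\sqrt{-2}-\omega,\quad b_0=\omega^2+\omega\sqrt{-2}.
\end{equation}

\begin{lemma}\label{lemRigid}
Let $R_1,R_2,R_3\in GL_3(\C)$ be complex reflections with non-trivial eigenvalues $\omega,\omega,-\omega^2$. Suppose that the products $R_1R_2$, $R_2R_3$ and $M=R_1R_2R_3$ have eigenvalues $e^{2\pi im/24}$, where $m$ runs through
\begin{equation}\label{spectra}
\{0,4,12\},\qquad\{0,15,21\},\qquad\{11,16,17\},
\end{equation}
respectively. Then the triple is simultaneously conjugate to (\ref{matrices}).
\end{lemma}
\begin{proof}
The image of $M-1$ lies in the span of the roots. As $M-1$ is invertible, the roots $e_1,e_2,e_3$ form a basis. Write $R_je_l=e_l+a_{jl}e_j$. Then
\begin{gather*}
\tr R_jR_l=3+a_{jj}+a_{ll}+a_{jl}a_{lj},\qquad \det(M-1)=\det(a_{jl}),\\
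\tr M=3+\sum_ja_{jj}+\sum_{j<l}a_{jl}a_{lj}+a_{12}a_{23}a_{31}.
\end{gather*}
The determinant formula holds because $M-1$ is the product of a unitriangular matrix and $(a_{jl})$.

By (\ref{spectra}), $\tr R_1R_2=1+\omega$ and $\tr R_2R_3=1-\sqrt{-2}$. This gives $a_{12}a_{21}=-\omega$ and $a_{23}a_{32}=-\theta$. After rescaling the roots, $(a_{jl})$ has the form (\ref{cartan}) with unknown entries $a,b$ in place of $a_0,b_0$.

The characteristic polynomial of $M$ is $(\lambda-\omega^2)(\lambda^2-\omega\sqrt{-2}\,\lambda-\omega^2)$. So the trace and determinant formulas become
\begin{align*}
\theta a+ab&=\omega^2(1-\sqrt{-2}),\\
\theta a+\omega b-(\omega-1)ab&=\omega^2(2+\sqrt6)-(\omega-1)\sqrt{-2}.
\end{align*}
Both equations hold for $(a,b)=(a_0,b_0)$. Put $\delta=ab-a_0b_0$. Subtracting the equations for $(a_0,b_0)$, we get $a=a_0-\delta/\theta$ and $b=b_0+\delta$. Multiplying these two relations gives
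\begin{equation*}
\delta=\delta\,(a_0-b_0/\theta)-\delta^2/\theta.
\end{equation*}
Since $b_0=\theta(a_0-1)$, it follows that $\delta=0$.
\end{proof}

\begin{theorem}\label{thmGen}
The lattice $\Gamma$ is conjugate to the projective group generated by the matrices (\ref{matrices}). Its adjoint trace field is $\Q(\sqrt6)$, and it is not arithmetic.
\end{theorem}
\begin{proof}
The complement of the curves $C_j$ in $X$ is the complement of $(x^2-4pq)(x-p-q)=0$ in the $(\tau,x)$-plane. Its fundamental group surjects onto $\Gamma$. The equation is monic in $x$. By the Zariski--van Kampen theorem, this group is generated by positive meridians $\gamma_1,\gamma_2,\gamma_3$ around $u_1<u_2<u_3$ in the line $\tau=1$. We join them to a base point through one half-plane, chosen so that $\gamma_1\gamma_2\gamma_3$ is a positive loop around all three points. Their images in $\Gamma$ lift to complex reflections $R_1,R_2,R_3\in U(2,1)$ with positive roots and non-trivial eigenvalues $\omega,\omega,-\omega^2$.

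We check the conditions (\ref{spectra}). For $0<\tau<3$ the points $u_1<u_2<u_3$ remain real and distinct. The first two collide at $\tau=0$, and the last two collide at $\tau=3$.

At $\tau=0$ the reflections $R_1,R_2$ become standard generators of the local group $G_4$. Hence $R_1R_2$ has eigenvalues $1,e^{2\pi i/6},-1$.

The loop $\gamma_2\gamma_3$ is freely homotopic to a small circle around $x=u_3$ in the line $\tau=3$. By (\ref{chartO2}), the eigenvalues of $R_2R_3$ are $\mu,\ e^{2\pi i/8}\mu,\ -i\mu$ for some $\mu$. Their product is $-1$, so $\mu^3=e^{2\pi i\cdot5/8}$. One of them equals $1$, because a product of two reflections has a fixed vector. These conditions force $\mu=e^{-2\pi i/8}$, which gives the second set in (\ref{spectra}).

Let $\Sigma$ be the closure of the line $\tau=1$. It is a sphere with cone points of orders $3,3,6,24$, the last one at $O$. By (\ref{chartO}), the eigenvalues of $M=R_1R_2R_3$ are
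\begin{equation*}
\lambda,\qquad e^{-2\pi i/24}\lambda,\qquad -i\lambda,
\end{equation*}
where $\lambda$ belongs to a negative eigenvector. From $\det M=-\omega$ we get $\lambda^3=e^{2\pi i/8}$. In particular $M^{24}=1$, so the $R_j$ define a representation $\rho$ of the orbifold group of $\Sigma$ in $U(2,1)$. By (\ref{inters}) and (\ref{KD}),
\begin{equation}\label{drho}
d(\rho)=\tfrac13(K_X+D)\cdot H=\tfrac7{24}.
\end{equation}
Lemma \ref{lemDeg} gives $\lambda=e^{\pm2\pi i\cdot7/24}$. Only the lower sign is compatible with the value of $\lambda^3$. This gives the third set in (\ref{spectra}), and Lemma \ref{lemRigid} proves the first statement.

The matrices (\ref{matrices}) have entries in $\ell$, so the adjoint trace field is contained in $k$. It equals $k$ because
\begin{equation*}
|\tr M|^2=|\omega+\sqrt{-2}|^2=3+\sqrt6.
\end{equation*}
As $\Gamma$ is not cocompact, it is not arithmetic.
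\end{proof}

The matrices (\ref{matrices}) preserve the Hermitian form with matrix
\begin{equation*}
h=\diag\bigl(\omega^2-1,\ \omega^2-1,\ (3+\sqrt6)\omega^2\bigr)\,A.
\end{equation*}
Its diagonal entries are $3,3,3+\sqrt6$. Its principal minors on the index sets $\{1,2\}$, $\{2,3\}$ and $\{1,2,3\}$ are
\begin{equation}\label{minors}
6,\qquad-\sqrt6\,(3+\sqrt6),\qquad-3(3+\sqrt6)^2.
\end{equation}
Hence both $h$ and $h^\sigma$ have signature $(2,1)$, and the roots $e_j$ are positive for both. From now on we regard $\Gamma$ as a subgroup of $\G(k)$, as in subsection \ref{secInv}.

\subsection{The commensurability class}

\begin{proposition}\label{propV}
We have $v(\Gamma)=1/16$.
\end{proposition}
\begin{proof}
The cusps are smooth points of $X$, so $H^2(X^\circ;\Q)=H^2(X;\Q)$. Thus $v(\Gamma)$ is the self-intersection of $c=c_\Gamma$ on $X$. We compute $c\cdot C_4$ and $c\cdot H$.

The local fundamental group of the complement of $C_1\cup C_2$ at the point (e) is generated by $\gamma_2$ and $\gamma_3$. So the orbifold group of a neighbourhood of $C_4$ maps into $\langle R_2,R_3\rangle$. By (\ref{minors}), the form $h^\sigma$ is positive definite on the span of $e_2,e_3$. The orthogonal line is negative, and it is fixed by $R_2^\sigma$ and $R_3^\sigma$. Hence the line bundle defining $c$ is flat near $C_4$, and $c\cdot C_4=0$.

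Next, $c\cdot H=3d(\rho^\sigma)$, where $\rho$ is as in (\ref{drho}). The characteristic polynomial of $M^\sigma$ is $(\lambda-\omega^2)(\lambda^2+\omega\sqrt{-2}\,\lambda-\omega^2)$, and $R_1^\sigma R_2^\sigma$ has the same eigenvalues as $R_1R_2$. So the eigenvalues of these two matrices are $e^{2\pi i\mu_j}$ and $e^{2\pi i\mu_j'}$, where
\begin{equation*}
(\mu_1,\mu_2,\mu_3)=\tfrac1{24}(-1,5,16),\qquad(\mu_1',\mu_2',\mu_3')=\tfrac1{24}(0,4,12).
\end{equation*}
Let $w$ be an eigenvector of $M^\sigma$ for $\mu_1$. Let $\Pi$ be the $h^\sigma$-orthogonal projection onto $\C e_3$. Then $R_1^\sigma R_2^\sigma=M^\sigma\bigl(1+(e^{-\pi i/3}-1)\Pi\bigr)$, and therefore
\begin{equation*}
\frac{\det(\lambda-R_1^\sigma R_2^\sigma)}{\det(\lambda-M^\sigma)}=1+(1-e^{-\pi i/3})\tr\bigl((\lambda-M^\sigma)^{-1}M^\sigma\Pi\bigr).
\end{equation*}
We take residues at $\lambda=e^{2\pi i\mu_1}$ and use $\sum\mu_j-\sum\mu_j'=1/6$. This gives
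\begin{equation*}
\frac{|h^\sigma(w,e_3)|^2}{h^\sigma(w,w)\,h^\sigma(e_3,e_3)}=\frac{\prod_{j=1}^3\sin\pi(\mu_1-\mu_j')}{\sin\frac\pi6\,\prod_{j=2}^3\sin\pi(\mu_1-\mu_j)}.
\end{equation*}
All five differences on the right lie in $(-1,0)$, so the right-hand side is negative. Thus $w$ is a negative vector.

We have $\chi^{\mathrm{orb}}(\Sigma)=-9/8$. Lemma \ref{lemDeg} now gives $d(\rho^\sigma)\equiv\pm1/24\pmod\Z$ and $|d(\rho^\sigma)|\leq9/16$. Hence $d(\rho^\sigma)=\pm1/24$ and $c\cdot H=\pm1/8$. By (\ref{inters}) we get $c=\pm\frac12H$, and so $c^2=1/16$.
\end{proof}

\begin{theorem}\label{thmFive}
Let $\Lambda\subset PU(2,1)$ be a lattice commensurable with $\Gamma$. Then the numerator of $\chi(\Lambda)$, written in lowest terms, is divisible by $5$.
\end{theorem}
\begin{proof}
Conjugation by an isometry does not change $\chi(\Lambda)$. So we may assume that $\Lambda\cap\Gamma$ has finite index in both groups. Let $g\in\Lambda$. Conjugation by $g$ maps the Zariski dense subset $\Gamma\cap g^{-1}\Gamma g$ of $\G(k)$ into $\G(k)$, so it is defined over $k$. Since $\G$ is adjoint, $g\in\G(k)$. Thus Proposition \ref{propInv} applies to $\Lambda$.

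Both $\chi$ and $v$ are multiplied by the index on passing to $\Lambda\cap\Gamma$. By Theorem \ref{thmBall} and Proposition \ref{propV},
\begin{equation*}
\chi(\Lambda)=\frac{\chi(\Gamma)}{v(\Gamma)}\,v(\Lambda)=\frac{40}3\,v(\Lambda)\in5\,\Z_{(5)}.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}\label{corNew}
The lattice $\Gamma$ belongs to none of the 22 commensurability classes of non-arithmetic lattices listed in \cite{DPP2}. It is not commensurable with the group induced on a two-dimensional mirror, or intersection of mirrors, by a lattice of higher dimension from \cite{DM} or \cite{CHL}.
\end{corollary}
\begin{proof}
The list in \cite{DPP2} includes the lattices of Mostow and of Deligne--Mostow. By the tables given there, only two of its classes have adjoint trace field $\Q(\sqrt6)$. They are represented by the sporadic groups $\mathcal S(3,\sigma_1)$ and $\mathcal S(6,\sigma_1)$, whose Euler characteristics are $2/9$ and $43/72$. Both are excluded by Theorem \ref{thmFive}.

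By \cite{De3}, a lattice of \cite{DM} or \cite{CHL} in dimension at least three is either arithmetic or has adjoint trace field $\Q(\sqrt3)$. A lattice induced on an intersection of mirrors is then arithmetic, or has adjoint trace field contained in $\Q(\sqrt3)$. Both cases are excluded by Theorem \ref{thmGen}.
\end{proof}

\section{Remarks on almost duality}\label{sec4}

\subsection{The flat structure}

By a polynomial flat structure on $\C^n$ we mean the following data (cf. \cite{Ma,AL,KMS}). There are coordinates $t_j$ of degrees $d_j$, with $d_1=1$, and a commutative associative product $\circ$ on vector fields with unit $e=\partial_{t_1}$. The structure constants are $c^l_{jm}=\partial_{t_j}\partial_{t_m}g^l$, where $g^l$ is a homogeneous polynomial of degree $1+d_l$. We write $\nabla$ for the connection with flat coordinates $t_j$, and we put
\begin{equation*}
E=\sum d_jt_j\partial_{t_j},\qquad W=\nabla E=\diag(d_1,\dots,d_n).
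\end{equation*}

Take coordinates $x,r,z$ on $\C^3$ of degrees $1,\frac14,\frac1{24}$, and put $s=z^6$. Let $u_j$ be given by (\ref{pq}) and (\ref{ui}). Define $\circ$ by declaring $U_j=x-u_j$ to be canonical coordinates, so that the vector fields $\pi_j=\partial_{U_j}$ are orthogonal idempotents. Then $e=\partial_x$ and $E=\sum U_j\pi_j$. The discriminant $\det(E\circ)=U_1U_2U_3$ is the equation of $C_1\cup C_2$.

\begin{proposition}\label{propFlat}
The product $\circ$ defines a polynomial flat structure with flat coordinates
\begin{equation*}
t_1=x+\phi,\qquad t_2=r+\tfrac15s,\qquad t_3=z,
\end{equation*}
where
\begin{equation*}
\phi=-\tfrac{21}2r^4-210\,r^3s-135\,r^2s^2-66\,rs^3-\tfrac{627}{46}s^4.
\end{equation*}
\end{proposition}
\begin{proof}
Put $V=-r(r+5s)\partial_r+\frac16z(7r+3s)\partial_z$. Multiplying in canonical coordinates, we find
\begin{align*}
\partial_r\circ\partial_r&=6912\,rs(r+s)^2(7r+3s)^2e+36(3r-s)V,\\
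\partial_r\circ\partial_z&=6z^5\bigl(6912\,r^2(r+s)^2(7r+3s)(r+5s)\,e-12(7r+3s)V\bigr),\\
\partial_z\circ\partial_z&=36z^4\bigl(6912\,r^3(r+s)^2(r+5s)^2e-(64r^2+84rs+36s^2)V\bigr).
\end{align*}
So the product is polynomial and homogeneous. The connection is given by $\nabla e=0$ and
\begin{equation*}
\nabla_r\partial_r=\phi_{rr}e,\qquad\nabla_r\partial_z=\phi_{rz}e,\qquad\nabla_z\partial_z=(\phi_{zz}-6z^4\phi_r)e+6z^4\partial_r.
\end{equation*}
The potentials $g^l$ exist if and only if the covariant derivative of the product is a symmetric tensor. This amounts to the two identities
\begin{align*}
\nabla_z(\partial_r\circ\partial_r)-\nabla_r(\partial_r\circ\partial_z)&=\phi_{rz}\partial_r-\phi_{rr}\partial_z,\\
\nabla_z(\partial_r\circ\partial_z)-\nabla_r(\partial_z\circ\partial_z)&=\partial_r\circ\nabla_z\partial_z-\phi_{rz}\partial_z.
\end{align*}
Both follow by substituting the formulas above and comparing coefficients.
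\end{proof}

\subsection{Twisted periods}

Let $\nu\neq0$. A twisted period of degree $\nu$ is a function $y$ with $Ey=\nu y$ whose differential $\eta=dy$, written as a row vector in flat coordinates, satisfies
\begin{equation}\label{okubo}
\partial_{t_j}\eta=\eta\,(\nu-W)\,(E\circ)^{-1}(\partial_{t_j}\circ).
\end{equation}
This system is integrable \cite{KMS}, and its solutions are closed forms. So the twisted periods form a local system of rank three outside the discriminant. Let $Y=(y_1,y_2,y_3)^T$ be a basis.

\begin{theorem}\label{thmPeriods}
For $\nu=-7/24$ and a suitable choice of basis, the map $(y_1:y_2:y_3)$ is the multivalued inverse of the quotient map $\B\to X^\circ$.
\end{theorem}
\begin{proof}
Fix generic values of $r$ and $z$. The equation (\ref{okubo}) with $j=1$ is a Fuchsian system in $x$. Its residue at $u_j$ has rank one and trace $\nu-dU_j(W\pi_j)$. This trace is constant along each component of the discriminant, by integrability. At infinity the exponents are $\nu-d_j$.

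Consider the points (a) and (e), where two canonical coordinates vanish. There $E=U_j\pi_j$, with $j=3$ and $j=1$ respectively. Proposition \ref{propFlat} gives the following values:
\begin{equation*}
\begin{array}{c|cc}
&dU_j(W\pi_j)&dU_j(W^{-1}\pi_j)\\\hline
\text{(a)}&13/24&65/6\\
\text{(e)}&3/8&20/3
\end{array}
\end{equation*}
The first column shows that the residues at $u_1,u_2,u_3$ have traces $-\frac23,-\frac23,-\frac56$. So the local monodromies are complex reflections with eigenvalues $\omega,\omega,-\omega^2$.

On the lines through (a) and (e) the system is still Fuchsian. The non-zero exponents at the merged pole are $\nu$ minus the eigenvalues of the compression of $W$ to $\ker dU_j$. This compression has trace $\frac{31}{24}-dU_j(W\pi_j)$ and determinant $\frac1{96}dU_j(W^{-1}\pi_j)$. Its eigenvalues are therefore $\frac{13}{24},\frac5{24}$ at (a), and $\frac{20}{24},\frac2{24}$ at (e). Together with the exponents at infinity, this gives exactly the conditions (\ref{spectra}). By Lemma \ref{lemRigid} we can choose $Y$ so that its monodromy along the line is given by (\ref{matrices}).

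Now restrict the inverse of the quotient map to the same line. By (\ref{drho}), the pull-back of $\mathcal O(-1)$ has degree $7/24$, and its isotropy is trivial at the points $u_j$. So it has a section vanishing only at $O$. This section is a multivalued vector function $\widetilde Y(x)$ which lifts the inverse map and has monodromy (\ref{matrices}). It is bounded at the $u_j$, and it is $O(|x|^{\nu})$ at infinity.

Let $\Xi$ be the matrix with columns $\partial_{t_j}Y$, and put $f=\Xi^{-1}\partial_x\widetilde Y$. The vector $f$ is single-valued. It is holomorphic at $u_j$, because the exponents of $\Xi$ there are $1/b_j-1,0,0$, where $b_j$ is the order of $R_j$. At infinity we have $\Xi=\mathrm{const}\cdot x^{\nu-W}(1+O(1/x))$. So the $j$-th component of $(1+O(1/x))f$ is $O(|x|^{d_j-1})$. Hence $f$ is constant and equals $(f_1,0,0)^T$. Then $\widetilde Y-f_1Y$ is a constant vector fixed by the monodromy, and so it vanishes.

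Thus the two maps agree on each generic line, up to a projective transformation which intertwines their monodromies. The monodromy is irreducible and locally constant in $(r,z)$, so this transformation does not depend on the line.
\end{proof}

\begin{remark}
For $\nu=1/24$ the coordinate $t_3$ is itself a twisted period. The quotient system has rank two, with exponent differences $\frac23,\frac23,\frac12,\frac14$ up to signs and integer shifts. These are the local data of an eight-branch octahedral solution of Painlev\'e VI (see \cite{Bo}, and Solution 10 in \cite{LT}), which is how the quartics (\ref{pq}) arose. Flat structures attached to algebraic solutions of Painlev\'e VI were introduced in \cite{KMS}, and we claim no novelty for the existence of the one in Proposition \ref{propFlat}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} A. Arsie, P. Lorenzoni, Complex reflection groups, logarithmic connections and bi-flat $F$-manifolds, Lett. Math. Phys. 107 (2017), 1919--1961.

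\bibitem{BHH} G. Barthel, F. Hirzebruch, T. H\"ofer, Geradenkonfigurationen und Algebraische Fl\"achen, Vieweg, 1987.

\bibitem{Bo} P. Boalch, Some explicit solutions to the Riemann--Hilbert problem, in: Differential Equations and Quantum Groups, IRMA Lect. Math. Theor. Phys. 9 (2007), 85--112.

\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, Geometric structures on the complement of a projective arrangement, Publ. Math. IH\'ES 101 (2005), 69--161.

\bibitem{DM} P. Deligne, G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{De1} M. Deraux, Non-arithmetic ball quotients from a configuration of elliptic curves in an Abelian surface, Comment. Math. Helv. 93 (2018), 533--554.

\bibitem{De2} M. Deraux, Non-arithmetic lattices and the Klein quartic, J. Reine Angew. Math. 754 (2019), 253--279.

\bibitem{De3} M. Deraux, A new nonarithmetic lattice in $PU(3,1)$, Algebr. Geom. Topol. 20 (2020), 925--963.

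\bibitem{DPP1} M. Deraux, J. R. Parker, J. Paupert, New non-arithmetic complex hyperbolic lattices, Invent. Math. 203 (2016), 681--771.

\bibitem{DPP2} M. Deraux, J. R. Parker, J. Paupert, New nonarithmetic complex hyperbolic lattices II, Michigan Math. J. 70 (2021), 135--205.

\bibitem{Du1} B. Dubrovin, Geometry of 2D topological field theories, Lecture Notes in Math. 1620 (1996), 120--348.

\bibitem{Du2} B. Dubrovin, On almost duality for Frobenius manifolds, Amer. Math. Soc. Transl. Ser. 2, 212 (2004), 75--132.

\bibitem{FVW} M. Feigin, D. Valeri, J. Wright, Flat coordinates of algebraic Frobenius manifolds in small dimensions, arXiv:2309.01577.

\bibitem{Gi} A. Givental, Twisted Picard--Lefschetz formulas, Funct. Anal. Appl. 22 (1988), 10--18.

\bibitem{KM} A. Kappes, M. M\"oller, Lyapunov spectrum of ball quotients with an application to commensurability questions, Duke Math. J. 165 (2016), 1--66.

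\bibitem{KMS} M. Kato, T. Mano, J. Sekiguchi, Flat structure on the space of isomonodromic deformations, SIGMA 16 (2020), 110.

\bibitem{Ko} R. Kobayashi, Uniformization of complex surfaces, Adv. Stud. Pure Math. 18-II (1990), 313--394.

\bibitem{KNS} R. Kobayashi, S. Nakamura, F. Sakai, A numerical characterization of ball quotients for normal surfaces with branch loci, Proc. Japan Acad. Ser. A 65 (1989), 238--241.

\bibitem{LT} O. Lisovyy, Yu. Tykhyy, Algebraic solutions of the sixth Painlev\'e equation, J. Geom. Phys. 85 (2014), 124--163.

\bibitem{Ma} Yu. I. Manin, $F$-manifolds with flat structure and Dubrovin's duality, Adv. Math. 198 (2005), 5--26.

\bibitem{Mc} C. T. McMullen, The Gauss--Bonnet theorem for cone manifolds and volumes of moduli spaces, Amer. J. Math. 139 (2017), 261--291.

\bibitem{Mo} G. D. Mostow, On a remarkable class of polyhedra in complex hyperbolic space, Pacific J. Math. 86 (1980), 171--276.

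\bibitem{To} D. Toledo, Representations of surface groups in complex hyperbolic space, J. Differential Geom. 29 (1989), 125--133.

\bibitem{Yu} C. Yu, A nonarithmetic lattice from a mirror in the Couwenberg--Heckman--Looijenga construction, arXiv:2611.00270.

\end{thebibliography}

\end{document}
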